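\documentclass[10pt]{amsproc}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{prop}{Proposition}[section]
 \newtheorem{lem}{Lemma}[section]
 \newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
 \newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
 \newtheorem{rem}{Remark}[section]
 \numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}

\title[Sums of two affine Cantor sets]{Sums of two affine Cantor sets: \\ intervals for every scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

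\begin{abstract}
Let $K$, $K'$ be affine Cantor sets whose dimensions add up to more than $1$. We give deterministic conditions under which $K+\lambda K'$ contains an interval for \emph{every} $\lambda\neq0$. It is enough that the contraction ratios are algebraic and three of them are multiplicatively independent; three cannot be lowered to two. For homogeneous Cantor sets it is enough that the two ratios are multiplicatively independent and one of them avoids a fixed set of Hausdorff dimension zero. For an arbitrary pair, the exceptional $\lambda$ form a set of dimension zero. We also prove that Bernoulli convolutions have H\"older continuous densities for all parameters in $(1/2,1)$ outside a set of dimension zero. The main tool is an entropy inequality which compares an individual fiber of the sum with the average fiber.
\end{abstract}
\maketitle

\section{Introduction and main results}

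\subsection{Introduction}
Palis conjectured that the sum of a generic pair of dynamically defined Cantor sets is either Lebesgue null or contains an interval \cite{PT}. The sum is null when the dimensions $d$, $d'$ satisfy $d+d'<1$, so the problem is to find intervals when $d+d'>1$. Moreira and Yoccoz solved it for nonlinear Cantor sets \cite{MY}. Takahashi adapted their method to affine Cantor sets \cite{T1,T2}. His perturbations move the pieces of a very deep generation independently, so they leave the finite-dimensional family in which the conjecture is posed. The basic example is the family of central Cantor sets $C_a\subset[0,1]$ with two pieces of ratio $a$. Solomyak showed that $C_a+C_b$ has positive measure for almost every pair with $d+d'>1$ \cite{So}. Intervals were found in parts of this region, by Newhouse's Gap Lemma and by Pourbarat \cite{Po}. Whether they occur almost everywhere is asked in \cite{T1}.

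For positive measure, much more than an almost everywhere statement is known. Building on Hochman's work \cite{Ho}, Shmerkin \cite{Sh1,Sh2} and Shmerkin and Solomyak \cite{SS} obtained absolute continuity, and $L^p$-densities for all finite $p$, outside sets of parameters of dimension zero. Absolute continuity for every scaling was recently proved by Algom, Rodriguez Hertz and Wang \cite{ARW} when one set is nonlinear, and by Jin and Sahlsten \cite{JS} for some self-similar measures under Diophantine assumptions. None of these conclusions produces an interval. The usual way to obtain a continuous density is to convolve two $L^2$-densities. This needs total dimension above $2$, which two Cantor sets never have. For Bernoulli convolutions it works above $1/\sqrt2$ \cite[Theorem 1.3]{Sh2}; see \cite{KK} for explicit parameters near $1$.

In this paper we obtain continuous densities and intervals at the threshold $d+d'>1$ itself. The argument neither perturbs the sets nor averages over a parameter. For this reason it applies to explicit pairs, to all scalings at once, and outside sets of dimension zero.

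\subsection{Affine Cantor sets and main results}

\begin{dfn}
An \emph{affine Cantor set} is a nonempty compact set $K=\bigcup_{i\in\A}f_i(K)$, where $2\leq|\A|<\infty$, $f_i(x)=r_ix+t_i$, $0<|r_i|<1$, and the sets $f_i(K)$ are pairwise disjoint. It is \emph{homogeneous with ratio $a$} if $r_i=a>0$ for all $i$. Its \emph{uniform measure} is then the law of $\sum_{j\geq1}a^{j-1}t_{w_j}$, where the $w_j$ are independent and uniform on $\A$.
\end{dfn}

The Hausdorff dimension of $K$ is denoted by $d$, and primes refer to a second set $K'$. Our topology on homogeneous Cantor sets keeps $\A$ fixed and is the Euclidean one on the parameters $(a,(t_i))$. We write $\|x\|$ for the distance from $x$ to $\Z$.

\begin{dfn}
Let $\theta>1$. A number $t\in[1,\theta]$ is \emph{$(\theta,n,\delta)$-special} if $\|t\theta^i\|\geq\delta$ for at most $\delta n$ of the indices $0\leq i<n$. Let $\E$ be the set of $a\in(0,1)$ such that, for every $\delta>0$, there are $(1/a,n,\delta)$-special numbers for infinitely many $n$.
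\end{dfn}

This is the exceptional set of Erd\H{o}s and Kahane \cite{Er,Ka}, and $\dim_H\E=0$ (Lemma \ref{EK}). We prove four theorems.

\begin{thm}\label{thm1}
Let $K$, $K'$ be homogeneous Cantor sets with ratios $a$, $b$. Assume that $d+d'>1$, $\log a/\log b\notin\Q$ and $a\notin\E$. Then
\begin{itemize}
\item[(i)] for every $\lambda\neq0$, the convolution of the uniform measures of $K$ and $\lambda K'$ has a H\"older continuous density;
\item[(ii)] for all homogeneous pairs $(\widetilde K,\widetilde K')$ in a neighborhood of $(K,K')$, the set $\widetilde K+\lambda\widetilde K'$ contains an interval for every $\lambda\neq0$.
\end{itemize}
\end{thm}

Thus the Palis dichotomy holds on an open and dense set of homogeneous pairs, simultaneously for all scalings. For central Cantor sets, the exceptional pairs $(a,b)$ with $d+d'>1$ lie in a relatively closed set which meets each horizontal and each vertical line in dimension zero.

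The next theorem has no exceptional set.

\begin{thm}\label{thm2}
Let $K$, $K'$ be affine Cantor sets with $d+d'>1$. Assume that the numbers $|r_i|$, $|r'_j|$ are algebraic and that some three of them are multiplicatively independent. Then $K+\lambda K'$ contains an interval for every $\lambda\neq0$.
\end{thm}

The translations are arbitrary real numbers. For example, $K$ can be generated by $x/2$ and $(x+4)/5$, and $K'=C_{1/6}$. Here $d+d'\approx1.026$.

\begin{thm}\label{thm3}
Let $K$, $K'$ be any affine Cantor sets with $d+d'>1$. Then $K+\lambda K'$ contains an interval for all $\lambda$ outside a set of Hausdorff dimension zero.
\end{thm}

\begin{rem}\label{sharp}
Let $K=\frac12C_{1/3}$ and $K'=\frac13C_{1/4}$, so that $d+d'>1$. If $\lambda=4^m3^{-n}$ with $m,n\geq0$, then $K+\lambda K'\subset3^{-n}(\Z+[0,5/6])$. Such $\lambda$ remain dense in $(0,\infty)$ when $n$ is required to be large. Hence the closed set of $\lambda>0$ for which $K+\lambda K'$ contains an interval of a given length is nowhere dense, and the interior is empty for a residual set of $\lambda>0$. So we cannot omit $\E$ in Theorem \ref{thm1}, replace three by two in Theorem \ref{thm2}, or make the exceptional set countable in Theorem \ref{thm3}. This coincidence of scales is not new. It underlies the singular convolutions of \cite{NPS} and the recent negative answer to the lower density form of Erd\H{o}s' question on sums of distinct powers of $3$ and $4$.
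\end{rem}

Finally we allow overlaps. The maps $\rho x+t_i$ $(i\in\A)$ are \emph{exponentially separated} if, for some $A$ and infinitely many $n$, the $|\A|^n$ numbers $\sum_{j\leq n}\rho^{j-1}t_{w_j}$ are at mutual distance at least $\rho^{An}$.

\begin{thm}\label{thm4}
Let $\rho\in(0,1)\setminus\E$ and $\rho|\A|>1$. If the maps $\rho x+t_i$ $(i\in\A)$ are exponentially separated, then their uniform self-similar measure has a H\"older continuous density, and so their attractor contains an interval. In particular, the law of $\sum\pm\rho^j$ has a H\"older continuous density for all $\rho\in(1/2,1)$ outside a set of Hausdorff dimension zero.
\end{thm}

\begin{rem}
We do not exhibit an explicit number outside $\E$, and our theorems do not cover individual sums such as $C_{1/3}+C_{1/4}$. The H\"older exponents are not explicit.
\end{rem}

\subsection{Structure of the paper}
Section \ref{series} writes our sums as random series and records their properties. In section \ref{outline} we state the key proposition and deduce Theorem \ref{thm1}. Section \ref{fibers} contains the new ingredient, the comparison of one fiber with the average fiber. The key proposition is proved in section \ref{keyproof}, and the other theorems in section \ref{rest}.

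We quote Shmerkin's theorem on $L^p$-dimensions \cite{Sh2}, Baker's theorem \cite{Ba}, and Hochman's separation result for Bernoulli convolutions \cite{Ho}. The idea of combining full dimension with Fourier decay is from \cite{Sh1}, and recurrent sets are from \cite{MY}. Section \ref{fibers} uses Lindeberg's exchange method, with a choice of scales similar to Tao's entropy decrement argument \cite{Ta}.

\section{Sums of Cantor sets and random series}\label{series}

\subsection{Flat families}
Fix $0<\rho<1$. A \emph{series} is a sequence $X=(X_j)_{j\geq1}$ of real random variables $X_j=x_j(w_j)$, where the letters $w_j$ are independent and uniform on finite sets $\A_j$. Put $S_n=X_1+\dots+X_n$. We denote the law of $S_n$ by $\mu_n$ and that of the whole sum by $\mu_\infty$. The shift of $X$ is $\sigma X=(\rho^{-1}X_{j+1})_{j\geq1}$. A \emph{family} is a set $\X$ of series with $\sigma\X\subset\X$ such that, for some constants $q$ and $R$,
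\[
|\A_j|\leq q,\qquad \sum_j\max|x_j|\leq R-1\qquad(X\in\X).
\]
Constants $C,c>0$, the word ``large'' and the symbol $o(\cdot)$ are always uniform over $X\in\X$.

\begin{dfn}
A family $\X$ is \emph{flat} if there is $k\geq2$ such that for every $m\geq1$ and $\epsilon>0$, and all large $n$,
\begin{equation}\label{flat}
\PP\Big(\Big|\sum_{j\leq n,\ \lceil j/m\rceil\not\equiv\iota\ (\mathrm{mod}\ k)}X_j-y\Big|\leq\rho^n\Big)\leq\rho^{(1-\epsilon)n}
\qquad(X\in\X,\ \iota\in\Z,\ y\in\R).
\end{equation}
\end{dfn}

In words, the series keeps Frostman exponents arbitrarily close to $1$ when every $k$th block of length $m$ is deleted. By independence, \eqref{flat} then holds for $S_n$ too.

\subsection{Renormalization}
Let $K$, $K'$ be compact sets, and write $\Sigma_\lambda=K+\lambda K'$. If affine maps $f$, $f'$ with slopes $r,r'>0$ send $K$, $K'$ into themselves, then
\begin{equation}\label{renorm}
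\Sigma_\lambda\supset f(0)+\lambda f'(0)+r\,\Sigma_{\lambda r'/r}.
\end{equation}

Now let $K$, $K'$ be homogeneous with ratios $a$, $b$, and put $\rho=a$. We identify $(b,1]$ with the circle $\T=(0,\infty)/b^{\Z}$, with the logarithmic metric. Let $T$ be the rotation $\lambda\mapsto\lambda/a$ of $\T$. For $\lambda\in(b,1]$ define
\[
X^\lambda_j=a^{j-1}t_{\omega_j}+\sum_{i\geq0:\ a^j<\lambda b^i\leq a^{j-1}}\lambda b^it'_{\omega'_i},
\]
with independent uniform $\omega_j\in\A$ and $\omega_i'\in\A'$. The letter $w_j$ is the list of symbols which occur in $X_j^\lambda$. Then $\sigma X^\lambda=X^{T\lambda}$, and $\mu_\infty$ is the convolution of the uniform measures of $K$ and $\lambda K'$. By \eqref{renorm}, every word $w$ of length $N$ satisfies
\begin{equation}\label{renorm2}
\Sigma_\lambda\supset S_N(w)+a^N\Sigma_{T^N\lambda}.
\end{equation}

\begin{lem}\label{sep}
For all $\lambda\in(b,1]$ outside a set of dimension zero there is $A$ such that, for all large $n$, the values of $X_1^\lambda+\dots+X_n^\lambda$ on distinct words differ by at least $a^{An}$.
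\end{lem}

\begin{proof}
The differences have the form $u+\lambda v$, where $(u,v)\neq(0,0)$ runs over at most $C^n$ pairs. Since the pieces of $K$ and of $K'$ are disjoint, each of $u$, $v$ is zero or has modulus at least $ca^n$. So for $A\geq2$ the $\lambda$ which fail at a large $n$ lie in $C^n$ intervals of length $Ca^{(A-1)n}$. Those which fail infinitely often form a set of dimension $O(1/A)$.
\end{proof}

We need the following case of \cite[Theorem 1.11]{Sh2}.

\begin{thm}[Shmerkin]\label{shm}
Let $(\Omega,T)$ be an irrational rotation of a circle, or a single point, and let $0<\varrho<1$. For $\lambda\in\Omega$ let $\Delta(\lambda)$ be a finitely supported probability measure, with a bounded number of atoms in a fixed bounded interval. Let $\nu_\lambda$ be the law of $\sum_{i\geq0}\varrho^iY_i$, where the $Y_i$ are independent with laws $\Delta(T^i\lambda)$. Assume that all $\nu_\lambda$ are non-atomic, and that for almost every $\lambda$
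\begin{itemize}
\item[(i)] the maps $\Delta$ and $\nu$ are continuous at $\lambda$, and $\Delta(\lambda)$ is uniform on its $N(\lambda)$ atoms;
\item[(ii)] for some $A$ and infinitely many $n$, distinct values of $(Y_i)_{i<n}$ give sums $\sum_{i<n}\varrho^iY_i$ which differ by at least $\varrho^{An}$.
\end{itemize}
If the mean of $\log N$ is at least $\log(1/\varrho)$, then for every $p>1$ we have $\sum_I\nu_\lambda(I)^p=2^{-(p-1)n+o(n)}$ uniformly in $\lambda\in\Omega$, where $I$ runs over the dyadic intervals of length $2^{-n}$.
\end{thm}

\begin{lem}\label{flatlem}
The following families are flat:
\begin{itemize}
\item[(a)] the single series $X_j=\rho^{j-1}t_{w_j}$, if $\rho|\A|>1$ and the maps $\rho x+t_i$ are exponentially separated;
\item[(b)] $\{X^\lambda:\lambda\in(b,1]\}$, if $d+d'>1$ and $\log a/\log b\notin\Q$.
\end{itemize}
\end{lem}

\begin{proof}
Let $s=\log|\A|/\log(1/\rho)$ in case (a) and $s=d+d'$ in case (b). Choose $k$ with $(1-1/k)s>1$. Given $m$ and $\iota$, let $\Delta$ be the law of the sum in \eqref{flat} with $n=km$, and let $\varrho=\rho^{km}$. We apply Theorem \ref{shm} over a point in case (a), and over $(\T,T^{km})$ in case (b).

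Separation at one length implies the same separation at smaller lengths, and it survives the deletion of terms. So (ii) holds, by assumption or by Lemma \ref{sep}. In case (b), $\Delta$ is continuous and uniform off a finite set, and $\nu$ is continuous off a countable set. Each $\nu_\lambda$ has a non-atomic self-similar convolution factor. The mean number of symbols from $\A'$ in $X_j^\lambda$ is $\log a/\log b$, so in both cases the mean of $\log N$ is $(1-1/k)s\log(1/\varrho)$.

Taking $p$ large, we obtain $\nu_\lambda(I)\leq|I|^{1-\epsilon/2}$ for all $\lambda$ and all short intervals $I$. The terms with $j>n$ add up to at most $R\rho^n$, so \eqref{flat} follows.
\end{proof}

\subsection{Good levels}
We write $\widehat\nu(\xi)=\int e^{-2\pi ix\xi}\,d\nu(x)$.

\begin{dfn}
Let $0<\gamma<1$. A series $X$ is \emph{$\gamma$-good at level $l$} if each of the series $\sigma^iX$, $0\leq i\leq l^2$, satisfies
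\begin{equation}\label{good}
|\widehat{\mu_l}(\xi)|\leq\rho^{\gamma l}\qquad\text{for }\rho^{-l}\leq|\xi|\leq\rho^{-(1+\gamma)l}.
\end{equation}
\end{dfn}

The next two lemmas are the Erd\H{o}s--Kahane argument in the form that we need.

\begin{lem}\label{EK}
We have $\dim_H\E=0$. For every $\theta>1$ and $\kappa>0$ there is $\delta>0$ such that, for large $n$, the $(\theta,n,\delta)$-special numbers lie in $e^{\kappa n}$ intervals of length $\theta^{1-n}$.
\end{lem}

\begin{proof}
Let $\theta$ range over a compact subset of $(1,\infty)$. For special $t$ write $t\theta^i=P_i+\epsilon_i$, with $P_i\in\Z$ and $|\epsilon_i|\leq1/2$. Then
\[
|P_{i+2}-P_{i+1}^2/P_i|\leq C\max(|\epsilon_i|,|\epsilon_{i+1}|,|\epsilon_{i+2}|).
\]
Thus $P_i$ and $P_{i+1}$ leave boundedly many choices for $P_{i+2}$. If $\delta<1/(2C)$, they determine it for all but $3\delta n$ indices. For small $\delta$ there are therefore at most $e^{\kappa n}$ sequences $(P_i)_{i<n}$. Each of them determines $\theta=P_{n-1}/P_{n-2}+O(\theta^{-n})$. Since $\kappa$ is arbitrary, $\dim_H\E=0$. For fixed $\theta$, the integer $P_{n-1}$ confines $t$ to an interval of length $\theta^{1-n}$.
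\end{proof}

\begin{lem}\label{goodlem}
{\rm(i)} If $\rho\notin\E$, then for some $\gamma$ all members of either family in Lemma \ref{flatlem} are $\gamma$-good at all large levels.

{\rm(ii)} Let $K$, $K'$ be any homogeneous Cantor sets and $\kappa>0$. There is $\gamma$ such that, for large $l$, the set
\[
Z_l=\{\lambda\in\T: X^\lambda\text{ is not $\gamma$-good at level }l\}
\]
is covered by $a^{-\kappa l}$ arcs of length $a^l$.
\end{lem}

\begin{proof}
Fix a positive difference $\tau$ of two of the $t_i$. We have
\[
|\widehat{\mu_l}(\xi)|\leq\prod_{j<l}\big(1-c\|\tau\rho^j\xi\|^2\big).
\]
Suppose that \eqref{good} fails at $\xi$, and write $\tau|\xi|=t\rho^{-n}$ with $t\in[1,1/\rho]$. Then $l-C\leq n\leq(1+\gamma)l+C$. The product contains all but $\gamma l+C$ of the numbers $\|t\rho^{-i}\|$, $0\leq i<n$, and at most $C\gamma l/\delta^2$ of those in the product are $\geq\delta$. Given $\delta$, it follows for small $\gamma$ and large $l$ that $t$ is $(1/\rho,n,\delta)$-special. This proves (i).

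For $X^\lambda$ the same argument applies to the terms coming from $K'$. It gives $\lambda\tau'|\xi|=t'b^{-n'}$, where $t'$ is $(1/b,n',\delta)$-special, $n'\leq Cl$ and $b^{n'}\leq Ca^l$. Hence $\lambda=\tau t'a^n/(\tau'tb^{n'})$. By Lemma \ref{EK}, for small $\delta$ these $\lambda$ lie in $a^{-\kappa l/2}$ arcs of length $a^l$. The preimages of these arcs under $T^i$, $i\leq l^2$, cover $Z_l$.
\end{proof}

\section{Outline of the proof of the main theorem}\label{outline}

\subsection{The key estimate}
Fix an even Schwartz function $\varphi$ with $\mathbf 1_{[-1,1]}\leq\widehat\varphi\leq\mathbf 1_{[-2,2]}$, and put $\varphi_j(x)=\rho^{-j}\varphi(\rho^{-j}x)$. Fix also a flat family $\X$ and $0<\gamma<1$.

\begin{prop}\label{key}
There is $c_1\in(0,1)$ such that the following holds for large $N$. If $X\in\X$ is $\gamma$-good at all levels in $[\sqrt N,N]$, then
\[
\|\mu_N*(\varphi_{N+L}-\varphi_N)\|_\infty\leq\rho^{c_1N}\qquad(0\leq L\leq\sqrt N).
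\]
\end{prop}

\begin{rem}
The corresponding bound in $L^2$ is easy. The difficulty is to control every point $x$. Take $n$ slightly below $N$. The renormalizations of $x$ are the bounded values of $\rho^{-n}(x-S_n)$. By the $L^2$-bound, the last $N-n$ terms behave badly only over a set of dimension less than $1$. So it is enough to show that the renormalizations of $x$ cannot concentrate on such a set. For the average $x$ this again follows from the $L^2$-bound. Section \ref{fibers} shows that no $x$ with many renormalizations is noticeably worse than the average.
\end{rem}

In the rest of this section we assume Proposition \ref{key}.

\subsection{Densities and recurrence}

\begin{lem}\label{holder}
If $X\in\X$ is $\gamma$-good at all large levels, then $\mu_\infty$ has a H\"older continuous density.
\end{lem}

\begin{proof}
Since $\mu_N$ is a convolution factor of $\mu_\infty$, the function $\mu_\infty*(\varphi_{N+1}-\varphi_N)$ is $O(\rho^{c_1N})$. By Bernstein's inequality its derivative is $O(\rho^{(c_1-1)N})$. Hence $\mu_\infty*\varphi_N$ converges uniformly to a $c_1$-H\"older function, which is the density of $\mu_\infty$.
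\end{proof}

\begin{lem}\label{cover}
Let $n$ be large and $N=n^8$. If $X\in\X$ is $\gamma$-good at all levels in $[n,N]$, then there is an interval $I(X)$ of length $\rho^{n^3}$, centered in $[-R,R]$, such that
\[
I(X)\subset\bigcup_w\big(S_N(w)+\rho^NJ\big)
\]
for every interval $J\subset[-n,n]$ of length at least $\rho^{2n^3}$.
\end{lem}

\begin{proof}
Let $F=\mu_N*\varphi_{n^2}$. Then $|F|\leq C\rho^{-n^2}$, $|F'|\leq C\rho^{-2n^2}$ and $\int_{-R}^RF\geq1/2$. So $F\geq1/(8R)$ within distance $\rho^{n^3}$ of some $x_0\in[-R,R]$. We center $I(X)$ at $x_0$. Applying Proposition \ref{key} to the factors $\mu_j$ of $\mu_N$, for $n^2\leq j\leq N$, we get
\begin{equation}\label{close}
\|\mu_N*\varphi_{N+L}-F\|_\infty\leq C\rho^{c_1n^2}\qquad(0\leq L\leq n^4).
\end{equation}
Take a Schwartz function $\psi\geq\mathbf 1_{[-1,1]}$ with $\widehat\psi$ supported in $[-1,1]$, and scale it like $\varphi$. Since $\mu_N*\psi_N=\mu_N*\varphi_N*\psi_N$, the case $L=0$ shows that intervals of length $\rho^N$ have $\mu_N$-measure at most $C\rho^{N-n^2}$.

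Suppose that $x\in I(X)$ is not covered, and let $x'$ be the center of $x-\rho^NJ$. Then $\mu_N$ has no atom closer to $x'$ than $\frac12\rho^{N+2n^3}$. As $|\varphi_j(y)|\leq C\rho^j/y^2$, it follows that
\[
|\mu_N*\varphi_{N+n^4}(x')|\leq C\rho^{n^4-4n^3-n^2}.
\]
But $F(x')\geq1/(8R)$, which contradicts \eqref{close}.
\end{proof}

The next lemma is the recurrent set criterion.

\begin{lem}\label{rec}
Let $\Sigma_i$ be nonempty compact sets and $I_i$ intervals, all inside one bounded set, and let $0<s<1$. Assume that for every index $i$ and every $x\in I_i$ there are an index $i'$ and an affine map $\Phi$ of slope $s$ with $x\in\Phi(I_{i'})$ and $\Phi(\Sigma_{i'})\subset\Sigma_i$. Then $I_i\subset\Sigma_i$ for all $i$.
\end{lem}

\begin{proof}
The finite number $D=\sup_i\sup_{x\in I_i}\mathrm{dist}(x,\Sigma_i)$ satisfies $D\leq sD$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
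For (i), replace $K'$ by $\lambda K'$ and apply Lemmas \ref{flatlem}(b), \ref{goodlem}(i) and \ref{holder} to $X^1$.

For (ii), fix $p$ with $a^p<b/4$. Take $n$ so large that Lemma \ref{cover} applies to every $X^\lambda$, and let $N=n^8$. Let $(\widetilde K,\widetilde K')$ be a perturbation, small in terms of $n$, with ratios $\tilde a$, $\tilde b$. Write $\widetilde\Sigma_\lambda=\widetilde K+\lambda\widetilde K'$. For $\lambda\in(\tilde b,1]$ choose $\lambda^\circ\in(b,1]$ with $|\lambda-\lambda^\circ|\leq2|b-\tilde b|$, and put $I_\lambda=I(X^{\lambda^\circ})$.

We apply \eqref{renorm} to the perturbed maps along the words $w$ of length $N$ of $X^{\lambda^\circ}$. This gives
\[
\widetilde\Sigma_\lambda\supset\widetilde S(w)+\tilde a^N\widetilde\Sigma_{\lambda'}.
\]
Here $\lambda'\in[b/2,2]$ does not depend on $w$, and $\widetilde S(w)-S_N(w)$ tends to zero with the perturbation, uniformly in $\lambda$ and $w$. Since $\lambda'\tilde a^{-p}>1$, we have $\lambda''=\lambda'\tilde a^{-p}\tilde b^j\in(\tilde b,1]$ for some $j\geq0$. By \eqref{renorm} again, $\widetilde\Sigma_{\lambda'}\supset z+\tilde a^p\widetilde\Sigma_{\lambda''}$, where $z$ is bounded independently of $n$.

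Let $J'=z+\tilde a^pI_{\lambda''}$ and let $J$ be its middle half. For large $n$, Lemma \ref{cover} applies to $J$. If the perturbation is small enough, then
\[
I_\lambda\subset\bigcup_w\big(S_N(w)+a^NJ\big)\subset\bigcup_w\big(\widetilde S(w)+\tilde a^NJ'\big).
\]
Lemma \ref{rec} gives $I_\lambda\subset\widetilde\Sigma_\lambda$ for all $\lambda\in(\tilde b,1]$. By \eqref{renorm}, every $\widetilde\Sigma_\lambda$ with $\lambda>0$ contains an affine copy of one of these sets. For $\lambda<0$ we repeat the argument with $-K'$. \qed

\section{Comparison of one fiber with the average fiber}\label{fibers}

In this section and the next, logarithms are to the base $1/\rho$. We write $H$ for Shannon entropy and $\II$ for mutual information. For a sequence $w$ and a set of indices $I$, the restriction is denoted by $w_I$.

\subsection{An exchange lemma}
Let $w$, $w'$ be independent random sequences of length $n$, and assume that the coordinates of $w'$ are independent. Let $\cP(m)$ be the partition of the integer interval $(0,n]$ into consecutive intervals of length $m$, the last one possibly shorter.

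\begin{dfn}
Let $m$ divide $m'$. For $I\in\cP(m)$, let $s^*$ be the left endpoint of the interval $(s^*,t^*]\in\cP(m')$ which contains $I$. Let $\tau_I$ be the total variation distance between the laws of $(w_{\leq s^*},w_I)$ and $(w_{\leq s^*},w'_I)$. We call $w$ \emph{$(m,m',\zeta)$-mixing} if $\sum_{I\in\cP(m)}|I|\tau_I\leq\zeta n$.
\end{dfn}

Thus a typical short block of $w$ looks like a block of $w'$ once the recent past is forgotten. The entropy of $w$ may still be much smaller than that of $w'$. The lemma says that, as additive noise, $w$ hides essentially no more than $w'$ does, whatever the signal is.

\begin{lem}\label{exchange}
For every $Q\geq2$ and $\epsilon>0$ there are $M\in\mathbb N$ and $\zeta>0$ with the following property. Let $u$, $w$, $w'$ be independent, finitely valued random elements of $(\Z^q)^n$. Assume that each $u_j$ takes at most $Q$ values and that $w'$ has independent coordinates. Let $m_0\mid m_1\mid\dots\mid m_M$ with $1/\zeta\leq m_0\leq n$, and assume that $w$ is $(m_i,m_{i+1},\zeta)$-mixing for all $i<M$. Then, for every function $\chi$ of $u$,
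\[
H(u\mid u+w,\chi)\leq H(u\mid u+w',\chi)+\epsilon n.
\]
\end{lem}

\begin{proof}
Take an integer $B>4\epsilon^{-1}\log Q$, let $M=B^2$, and choose $\zeta$ with $\zeta(\log Q+2\log2)\leq\epsilon/4$. All entropies below are conditioned on $\chi$, which we omit from the notation. Put $v=u+w$, $v'=u+w'$, $\cP_i=\cP(m_i)$ and $\Gamma=H(u\mid v)-H(u\mid v')$. Define
\[
A_i=\sum_{I=(s,t]\in\cP_i}H(u_I\mid v_{\leq t},v'_{>t}),\qquad
A_i'=\sum_{I=(s,t]\in\cP_i}H(u_I\mid v_{\leq s},v'_{>s}).
\]
Both lie in $[0,n\log Q]$.

\begin{claim}\label{cl1}
For every $i$ we have $\Gamma\leq A_i-A_i'$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\Psi(t)=H(u\mid v_{\leq t},v'_{>t})$, so that $\Gamma=\Psi(n)-\Psi(0)$. For $I=(s,t]$,
\begin{align*}
\Psi(t)&=H(u_I\mid v_{\leq t},v'_{>t})+H(u\mid u_I,v_{\leq t},v'_{>t}),\\
\Psi(s)&=H(u_I\mid v_{\leq s},v'_{>s})+H(u\mid u_I,v_{\leq s},v'_{>t}).
\end{align*}
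In the very last term we dropped $v_I'$. This is allowed because, given $u_I$, it reveals only $w'_I$, which is independent of everything else. The last term of the first line is at most that of the second line. Subtract and sum over $I\in\cP_i$.
\end{proof}

\begin{claim}\label{cl2}
For every $j\geq B$ there is $i$ with $j-B\leq i<j$ and $A_j\leq A_i'+\epsilon n/2$.
\end{claim}

\begin{proof}[Proof of the claim]
For $0<t\leq n$, let $\bar t$ be the right endpoint of the interval of $\cP_j$ containing $t$, and put $F_t=(u_{(t,\bar t]},v'_{>\bar t})$. For $i\leq j$ let
\[
h_i=\sum_{I=(s,t]\in\cP_i}H(u_I\mid v_{\leq s},F_t)\in[0,n\log Q].
\]
There is $i$ with $j-B\leq i<j$ and $h_{i+1}-h_i\leq\epsilon n/4$. From now on $I=(s,t]$ runs over $\cP_i$, and $s^*$ is the left endpoint of its parent in $\cP_{i+1}$. The chain rule, applied from right to left in each parent, gives $h_{i+1}=\sum_IH(u_I\mid v_{\leq s^*},F_t)$. Hence
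\begin{equation}\label{small}
\sum_I\II(u_I;v_{(s^*,s]}\mid v_{\leq s^*},F_t)=h_{i+1}-h_i\leq\epsilon n/4.
\end{equation}
The same chain rule in each interval of $\cP_j$ gives
\begin{equation}\label{e1}
A_j=\sum_IH(u_I\mid v_{\leq\bar t},F_t)\leq\sum_IH(u_I\mid v_I,v_{\leq s^*},F_t).
\end{equation}

Next we exchange $v_I$ for $v'_I$. Given $w_{\leq s^*}$, couple $w_I$ with a copy of $w_I'$ so that they differ with total probability $\tau_I$. Do this independently of $u$ and $w'_{>\bar t}$. Conditioning on whether the two differ, we find
\begin{equation}\label{e2}
H(u_I\mid v_I,v_{\leq s^*},F_t)\leq H(u_I\mid v'_I,v_{\leq s^*},F_t)+\tau_I|I|\log Q+\log2.
\end{equation}
There are at most $2\zeta n$ intervals $I$, so the error terms add up to at most $\epsilon n/4$.

Finally we restore $Y=v_{(s^*,s]}$. Write $W=(v_{\leq s^*},F_t)$. Since $w'_I$ is independent of $(u,Y,W)$,
\[
\II(u_I;Y\mid v_I',W)\leq\II(u_I,v_I';Y\mid W)=\II(u_I;Y\mid W).
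\]
Therefore
\begin{equation}\label{e3}
H(u_I\mid v'_I,v_{\leq s^*},F_t)\leq H(u_I\mid v'_I,v_{\leq s},F_t)+\II(u_I;v_{(s^*,s]}\mid v_{\leq s^*},F_t).
\end{equation}
The first term on the right does not change if we also condition on $w'_{(t,\bar t]}$, and then $v'_{>s}$ is known. So this term is at most $H(u_I\mid v_{\leq s},v'_{>s})$. The claim follows from \eqref{small}--\eqref{e3}.
\end{proof}

Suppose that $\Gamma>\epsilon n$. By the two claims, for each $j\geq B$ there is $i\in[j-B,j)$ with $A_i>A_j+\epsilon n/2$. Starting from $j=M$ we can take $B$ such steps. This gives some $A_i>n\log Q$, which is impossible.
\end{proof}

\subsection{Heavy fibers}
Let $\X$ be flat and $X\in\X$. We call a set of words $E\subset\A_1\times\dots\times\A_n$ \emph{$\delta$-heavy} if $\PP(E)\geq\rho^{(1+\delta)n}$ and, for some $x$, we have $|S_n-x|\leq R\rho^n$ on $E$. In this subsection $w$ is uniform on $E$, and $w'$ is an independent word which is uniform on the whole product.

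\begin{lem}\label{mix}
For every $m$ and $\zeta>0$ there are a multiple $m'$ of $m$ and $\delta>0$ such that, for large $n$ and every $\delta$-heavy $E$, the word $w$ is $(m,m',\zeta)$-mixing.
\end{lem}

\begin{proof}
Let $\delta$ be small. Choose a multiple $m'$ of $m$ so large that the sums in \eqref{flat}, with $m'$ in place of $n$, fall in any interval of length $4R\rho^{m'}$ with probability at most $\rho^{(1-\delta)m'}$. For sets of indices put
\[
D(J\mid J')=\sum_{j\in J}\log|\A_j|-H(w_J\mid w_{J'})\geq0.
\]

Let $V=(s,s+m']\in\cP(m')$ have full length. Number the intervals $I\in\cP(m)$ inside $V$ from left to right, and let $J_\iota$ be the union of those with number $\iota$ modulo $k$. On $E$, the letters in $(0,s]\cup J_\iota$ determine $\sum_{j\in V\setminus J_\iota}X_j$ up to an error $2R\rho^{s+m'}$. By the choice of $m'$, applied to $\sigma^sX$,
\[
D(V\setminus J_\iota\mid(0,s]\cup J_\iota)\geq(1-\delta)m'.
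\]
Put $D_I=D(I\mid(0,s])$. The chain rule and subadditivity give
\[
D(V\mid(0,s])\geq(1-\delta)m'+\sum_{I\subset J_\iota}D_I.
\]
Average over $\iota$ and sum over $V$. The left sides add up to at most $-\log\PP(E)\leq(1+\delta)n$. Hence $\sum_ID_I\leq k(2\delta n+m')\leq3k\delta n$, where the sum is over the $I$ contained in intervals $V$ of full length.

Pinsker's inequality gives $\tau_I\leq C\sqrt{D_I}$. By the Cauchy--Schwarz inequality,
\[
\sum_{I\in\cP(m)}|I|\tau_I\leq Cn\sqrt{3km\delta}+m'.
\]
This is at most $\zeta n$ if $\delta$ is small and $n$ is large.
\end{proof}

\begin{prop}\label{fiber}
For every $\epsilon>0$ there is $\delta>0$ such that for large $n$, every $\delta$-heavy $E$ and every $r>0$,
\[
H(\lfloor S_n(w)/r\rfloor)\geq H(\lfloor S_n(w')/r\rfloor)-(1+\epsilon)n.
\]
\end{prop}

\begin{proof}
Identify each $\A_j$ with a set of standard basis vectors of $\Z^q$. Then $S_n/r$ extends to a homomorphism $\pi:(\Z^q)^n\to\R$. Choose $G\geq2$ with $q\log(1+1/G)\leq\epsilon/4$. Let $u$ be uniform on $\{1,\dots,G\}^{qn}$ and independent of $(w,w')$, and put $\chi=\lfloor\pi u\rfloor$.

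Let $\omega$ be either $w$ or $w'$. We have $\lfloor\pi(u+\omega)\rfloor-\chi-\lfloor\pi\omega\rfloor\in\{0,1\}$. So $H(u\mid u+\omega,\chi)=H(\omega\mid u+\omega,\chi)$ differs from $H(\omega\mid u+\omega,\lfloor\pi\omega\rfloor)$ by at most $\log2$. Moreover,
\[
\II(\omega;u+\omega\mid\lfloor\pi\omega\rfloor)\leq\II(\omega;u+\omega)=H(u+\omega)-H(u)\leq\epsilon n/4.
\]
Thus
\begin{equation}\label{lift}
\big|H(u\mid u+\omega,\chi)-H(\omega\mid\lfloor\pi\omega\rfloor)\big|\leq\epsilon n/4+\log2.
\end{equation}

Take $M$ and $\zeta$ from Lemma \ref{exchange}, for $Q=G^q$ and $\epsilon/4$. Start with $m_0\geq1/\zeta$ and apply Lemma \ref{mix} $M$ times to obtain $m_1,\dots,m_M$. Let $\delta\leq\epsilon/8$ be smaller than the $M$ values which it provides. Lemma \ref{exchange} and \eqref{lift} give
\[
H(w\mid\lfloor\pi w\rfloor)\leq H(w'\mid\lfloor\pi w'\rfloor)+3\epsilon n/4+2\log2.
\]
Subtract this from $H(w)\geq H(w')-(1+\delta)n$.
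\end{proof}

\section{Proof of the key Proposition}\label{keyproof}

\subsection{The $L^2$-bound}
We use the standard fact that, for a probability measure $\nu$ and $r>0$,
\begin{equation}\label{planch}
r\int_{|\xi|\leq1/r}|\widehat\nu|^2\asymp\sum_{j\in\Z}\nu\big([jr,(j+1)r)\big)^2
\end{equation}
with absolute constants. Put $\beta=\gamma/k$.

\begin{lem}\label{L2}
If $l$ is large and $X\in\X$ satisfies \eqref{good}, then
\[
\int_{\rho^{-l}\leq|\xi|\leq\rho^{-(1+\beta/2)l}}|\widehat{\mu_l}|^2\leq\rho^{\beta l}.
\]
\end{lem}

\begin{proof}
Let $\nu_1,\dots,\nu_k$ be the laws of the sums in \eqref{flat} with $m=1$ and $n=l$. Each $X_j$ occurs in $k-1$ of them, so $|\widehat{\mu_l}|^2=|\widehat{\mu_l}|^{2/k}\prod_\iota|\widehat{\nu_\iota}|^{2/k}$. On our range the first factor is at most $\rho^{2\beta l}$. By \eqref{flat} and \eqref{planch}, the integral of each $|\widehat{\nu_\iota}|^2$ is at most $\rho^{-\beta l/2-o(l)}$. Apply H\"older's inequality.
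\end{proof}

\subsection{Proof of Proposition \ref{key}}
Let $l=\lfloor\beta N/4\rfloor$ and $n=N-l$. For large $N$ both are good levels, $n\leq l^2$, and $N\leq(1+\beta/2)n$. Let $\nu$ be the law of the sum of the first $l$ terms of $\sigma^nX$, and put $g=\nu*(\varphi_{l+L}-\varphi_l)$. For every $x$,
\begin{equation}\label{expect}
\mu_N*(\varphi_{N+L}-\varphi_N)(x)=\rho^{-n}\,\mathbb E\,g\big(\rho^{-n}(x-S_n)\big).
\end{equation}
Flatness and $L=o(N)$ give $|g|\leq\rho^{-o(N)}$ and $|g'|\leq\rho^{-l-o(N)}$. The rapid decay of $\varphi$ gives $|g|\leq\rho^{2N}$ outside $[-R,R]$. Lemma \ref{L2}, applied to $\sigma^nX$, gives $\int g^2\leq\rho^{\beta l}$.

Let $\mathcal B=\{|g|\geq\rho^{\beta l/8}\}\subset[-R,R]$. Each interval $[j\rho^l,(j+1)\rho^l)$ which meets $\mathcal B$ contains an interval of length $\rho^{l+\beta l/8+o(N)}$ on which $|g|\geq\frac12\rho^{\beta l/8}$. Comparing with $\int g^2$, we see that $\mathcal B$ meets at most $\rho^{-(1-\beta/2)l}$ of these intervals. Fix $x$, and let $E$ be the set of words of length $n$ with $\rho^{-n}(x-S_n)\in\mathcal B$. Take $\delta$ from Proposition \ref{fiber} with $\epsilon=\beta^2/16$.

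\begin{claim}
For large $N$ we have $\PP(E)<\rho^{(1+\delta)n}$.
\end{claim}

\begin{proof}[Proof of the claim]
Otherwise $E$ is $\delta$-heavy. Let $w$, $w'$ be as in Proposition \ref{fiber}. The integral of $|\widehat{\mu_n}|^2$ over $|\xi|\leq\rho^{-n}$ is at most $\rho^{-o(N)}$ by flatness. Over $\rho^{-n}\leq|\xi|\leq\rho^{-N}$ it is at most $1$ by Lemma \ref{L2}. Any probability vector $(p_j)$ has entropy at least $-\log\sum p_j^2$, so \eqref{planch} gives $H(\lfloor S_n(w')/\rho^N\rfloor)\geq N-o(N)$. By Proposition \ref{fiber},
\[
H(\lfloor S_n(w)/\rho^N\rfloor)\geq l-\beta^2N/16-o(N).
\]
On the other hand, $\lfloor S_n/\rho^N\rfloor$ takes at most $2\rho^{-(1-\beta/2)l}$ values on $E$. So the same entropy is at most $l-\beta^2N/8+C$, a contradiction.
\end{proof}

We split \eqref{expect} according to whether the argument of $g$ lies outside $[-R,R]$, in $[-R,R]\setminus\mathcal B$, or in $\mathcal B$. By flatness and the claim, its modulus is at most
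\[
\rho^{N}+\rho^{\beta l/8-o(N)}+\rho^{\delta n-o(N)},
\]
uniformly in $x$. This proves Proposition \ref{key}. \qed

\section{Proof of Theorem \ref{thm2}, Theorem \ref{thm3} and Theorem \ref{thm4}}\label{rest}

\subsection{Two lemmas}
The first lemma is standard; compare \cite{PS}.

\begin{lem}\label{hom}
Let $K$, $K'$ be affine Cantor sets with $d+d'>1$. Then suitable compositions of the $f_i$, and of the $f_j'$, generate homogeneous Cantor sets $K_0\subset K$ and $K_0'\subset K'$ whose dimensions add up to more than $1$. Under the assumptions of Theorem \ref{thm2}, their ratios can be taken multiplicatively independent.
\end{lem}

\begin{proof}
Take all compositions which use each $f_i$ exactly $n_i=2\lceil n|r_i|^d\rceil$ times. They have the common slope $a=\prod r_i^{n_i}>0$. Since $\sum|r_i|^d=1$, Stirling's formula shows that there are $a^{-d+o(1)}$ of them as $n\to\infty$. Do the same for $K'$, obtaining $b$. In Theorem \ref{thm2} one of the sets, say $K$, has two independent ratios. So some $|r_i|$ is independent of $b$. If $a$ and $b$ are dependent, we replace that $n_i$ by $n_i+2$.
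\end{proof}

For Theorem \ref{thm2} we cannot expect a given scaling to be good at all large levels. Lemma \ref{cover} needs only finitely many levels, and we will use the third ratio to steer around their bad sets.

\begin{lem}\label{avoid}
Let $L_1$ be a large integer and $L_{h+1}=L_h^2$. For $1\leq h\leq h_0$, let $\mathcal O_h\subset\Z^2$ have at most $L_h^{1/4}$ points in every square of side $3L_h$. Then there are integers $y(i)\geq0$, $i\geq0$, with $y(i+1)-y(i)\in\{0,1\}$ and $(i,y(i))\notin\bigcup_h\mathcal O_h$ for all $i$.
\end{lem}

\begin{proof}
Start with $y_{h_0+1}(i)=i/2$, and define $y_h=y_{h+1}+u_h$ for $h=h_0,\dots,1$ as follows. Write $L=L_h$. The function $u_h$ is linear between consecutive multiples of $L$, with values $v_m=u_h(mL)\in[0,2^{-h-1}L]$. Thus all $y_h$ have slopes in $[0,1]$. We require that $|y_h(i)-y|\geq\sqrt L$ for all $(i,y)\in\mathcal O_h$ with $i\geq0$.

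To find the $v_m$, let them first be independent and uniform. Over $[mL,(m+1)L]$, only the points of $\mathcal O_h$ in one square of side $3L$ can violate the requirement. Each does so with probability at most $2^{h+3}L^{-1/2}$. So the $m$th segment fails with probability less than $1/4$. Call a value of $v_m$ \emph{safe} if, given this value, the $m$th segment fails with probability less than $1/2$. The unsafe values have probability less than $1/2$. Hence for each safe $v_m$ there is a safe $v_{m+1}$ for which the $m$th segment does not fail, and we choose the $v_m$ inductively.

Finally, $0\leq y_1-y_h\leq\frac12\sqrt{L_h}$. So $y(i)=\lfloor y_1(i)\rfloor$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Take $K_0$, $K_0'$ from Lemma \ref{hom}, with independent ratios $a$, $b$. Among the squares of the $r_i$, $r_j'$ there is a number $r$ such that $a$, $b$, $r$ are multiplicatively independent. Exchanging the two sets if necessary, we may assume that $r$ is the slope of a map sending $K'$ into itself. We may also assume that $\lambda>0$. The series $X^\lambda$ refer to $(K_0,K_0')$, while $\Sigma_\lambda=K+\lambda K'$. Note that \eqref{renorm2} still holds.

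By Baker's theorem \cite[Theorem 3.1]{Ba}, a nonzero integer combination of $\log a$, $\log b$, $\log r$ with coefficients bounded by $B\geq2$ has modulus at least $B^{-C}$. So there is $A$ such that, in $\T$,
\begin{equation}\label{baker}
\mathrm{dist}(a^ir^y,1)\geq(2+|i|+|y|)^{-A}\qquad\big((i,y)\in\Z^2\setminus\{0\}\big).
\end{equation}
Apply Lemma \ref{goodlem}(ii) with $\kappa=1/(24A)$. Fix $p$ with $a^p\leq rb$. Let $n$ be large, $N=n^8$ and $P=N+p$. Put $l_h=2^{h-1}n$, $L_1=\lceil a^{-n/(2A)}\rceil$, $L_{h+1}=L_h^2$, and
\[
\mathcal O_h=\Big\{(i,y)\in\Z^2:\lambda a^{-Pi}r^y\in\bigcup_{l_h\leq l<2l_h}Z_l\Big\}.
\]
The union is covered by $a^{-3\kappa l_h}\leq L_h^{1/4}$ arcs of length $a^{l_h}$. By \eqref{baker}, distinct points $(i,y)$ in a square of side $3L_h$ give points of $\T$ at distance at least $(8PL_h)^{-A}>a^{l_h}$. So Lemma \ref{avoid} applies, with $h_0$ such that $l_{h_0}\geq N$.

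Let $\lambda_i\in(b,1]$ represent $\lambda a^{-Pi}r^{y(i)}$. Every $X^{\lambda_i}$ is $\gamma$-good at all levels in $[n,N]$, so Lemma \ref{cover} provides intervals $I_i=I(X^{\lambda_i})$. By the choice of $p$, we have $\lambda_{i+1}=(T^N\lambda_i)a^{-p}r^{y(i+1)-y(i)}b^j$ with $j\geq0$. Hence \eqref{renorm} and \eqref{renorm2} give
\[
\Sigma_{\lambda_i}\supset S_N(w)+a^N\big(z_i+a^p\Sigma_{\lambda_{i+1}}\big)
\]
for all words $w$ of $X^{\lambda_i}$, with $z_i$ bounded independently of $n$. For large $n$, Lemma \ref{cover} applies to $J=z_i+a^pI_{i+1}$. Lemma \ref{rec} then shows that $I_i\subset\Sigma_{\lambda_i}$ for all $i$.

Since $a^P<r$ and $y(i)\leq y(0)+i$, we have $\lambda a^{-Pi}r^{y(i)}>1$ for large $i$. By \eqref{renorm}, $\Sigma_\lambda$ then contains an affine copy of $\Sigma_{\lambda_i}$, and so it contains an interval. \qed

\subsection{Proof of Theorem \ref{thm3}}
By Lemma \ref{hom} we may assume that the sets are homogeneous. If $\log a/\log b\in\Q$, we pass to iterates so that $a=b$. It is enough to treat $\lambda\in(b,1]$, because the other values correspond to the countably many pairs $(K,\pm b^iK')$.

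In the irrational case, $X^\lambda$ belongs to a flat family by Lemma \ref{flatlem}(b). If $a=b$, then $X^\lambda$ is the series of the maps $ax+t_i+\lambda t'_j$. By Lemmas \ref{sep} and \ref{flatlem}(a), it is flat for all $\lambda$ outside a set of dimension zero. By Lemma \ref{goodlem}(ii), the $\lambda$ which lie in infinitely many $Z_l$ form a set of dimension at most $\kappa$. For all remaining $\lambda$, Lemma \ref{holder} gives a continuous probability density supported on $K+\lambda K'$. Since $\kappa$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm4}}
The first assertion follows from Lemmas \ref{flatlem}(a), \ref{goodlem}(i) and \ref{holder}. Hochman proved that the maps $\rho x\pm1$ are exponentially separated for all $\rho\in(1/2,1)$ outside a set of dimension zero \cite{Ho} (see also \cite[section 1.2]{Sh2}). Together with $\dim_H\E=0$, this gives the second assertion. \qed

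\begin{thebibliography}{99}
\bibitem{ARW} A.\ Algom, F.\ Rodriguez Hertz, Z.\ Wang, Absolutely continuous convolutions and projections of fractal measures, preprint (arXiv: 2609.36035).
\bibitem{Ba} A.\ Baker, \textit{Transcendental number theory}, Cambridge University Press, 1975.
\bibitem{Er} P.\ Erd\H{o}s, On the smoothness properties of a family of Bernoulli convolutions, \textit{Amer.\ J.\ Math.} \textbf{62} (1940), 180--186.
\bibitem{Ho} M.\ Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \textit{Ann.\ of Math.} \textbf{180} (2014), 773--822.
\bibitem{JS} X.\ Jin, T.\ Sahlsten, Diophantine conditions for absolute continuity of projections for self-similar measures, preprint (arXiv: 2611.12607).
\bibitem{Ka} J.-P.\ Kahane, Sur la distribution de certaines s\'eries al\'eatoires, \textit{Bull.\ Soc.\ Math.\ France, M\'em.} \textbf{25} (1971), 119--122.
\bibitem{KK} S.\ Kittle, C.\ Kogler, On $L^p$ density of self-similar measures and Bernoulli convolutions, preprint (arXiv: 2611.17277).
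\bibitem{MY} C.\ Moreira, J.-C.\ Yoccoz, Stable intersections of regular Cantor sets with large Hausdorff dimensions, \textit{Ann.\ of Math.} \textbf{154} (2001), 45--96.
\bibitem{NPS} F.\ Nazarov, Y.\ Peres, P.\ Shmerkin, Convolutions of Cantor measures without resonance, \textit{Israel J.\ Math.} \textbf{187} (2012), 93--116.
\bibitem{PT} J.\ Palis, F.\ Takens, \textit{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge University Press, 199
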